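\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title{A polynomial-time $(2+\epsilon)$-approximation for\\
Generalized Point-to-Point Connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\sem}{\setminus}
\newcommand{\subs}{\subseteq}
\newcommand{\empt}{\emptyset}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\mst}{\mathsf{mst}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\DD}{\mathcal{D}}
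\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\YY}{\mathcal{Y}}

\begin{document}
\maketitle

\begin{abstract}
Generalized Point-to-Point Connection (GP2P) asks for a cheapest forest
in which the supply of every component covers its demand. It contains
both Steiner Forest and $k$-MST. Primal-dual methods give ratio $2$ for
each of these, but for GP2P the best polynomial-time ratio was
$8+\ep$, due to Zhao and Xiao. Ratio $2+\ep$ was known for balanced
instances, and in time exponential in the number of demand nodes or of
optimum components.

We give a randomized polynomial-time $(2+\ep)$-approximation for every
fixed $\ep>0$, on general graphs and with charges encoded in binary.
Different components need different Lagrangian prices for supply, which
leads to a recursion of unbounded depth. We replace each region of dense
demand by one node with a convex export cost, and show that constant
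depth suffices for the sparse instances that remain.
\end{abstract}

\section{Introduction} \label{s:intro}

Suppose that some nodes of a network hold a commodity, others need it,
and an edge can carry any amount once it is bought. A set of edges is
then sufficient exactly when no component needs more than it holds.
With one demand node, the task is to decide which supplies to collect,
as in $k$-MST. With no spare supply, it is to decide which nodes share
a component, as in Steiner Forest. In general both decisions must be
made together.

\begin{center}
\fbox{\begin{minipage}{0.96\textwidth} \noindent
\underline{\sc Generalized Point-to-Point Connection (GP2P)} \\
{\em Input:} An undirected graph $G=(V,E)$, edge costs $c_e\ge0$, and
an integer charge $b(v)$ of either sign at each node. \\
{\em Output:} A cheapest $F\subs E$ such that $\sum_{v\in C}b(v)\ge0$
for each component $C$ of $(V,F)$.
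\end{minipage}} \end{center}

Instances are feasible, numbers are given in binary, and $\opt$ is the
optimum cost.

\begin{theorem} \label{t:main}
For every fixed $\ep>0$, a randomized polynomial-time algorithm finds a
feasible GP2P solution of expected cost at most $(2+\ep)\opt$.
\end{theorem}

Repetition gives the same ratio with high probability.

\medskip\noindent
{\bf Earlier work.}
Even, Kortsarz, and Slany \cite{EKS} obtained a ratio logarithmic in
the charges. Hajiaghayi, Khandekar, Kortsarz, and Nutov \cite{HKKN}
obtained $O(\log|V|)$ in pseudo-polynomial time, and Friggstad,
Salavatipour, and Sun \cite{FSS} did so in polynomial time. Nutov and
Vaknin \cite{NV} treated GP2P as the covering of a
disjointness-compliable family, with a ratio logarithmic in the number
$\tau$ of negative nodes. The first constant ratio, $8+\ep$, is due to
Zhao and Xiao \cite{ZX}.

Ratios near $2$ required a restriction. If the charges sum to zero, the
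method of Goemans and Williamson \cite{GW} gives ratio $2$ \cite{HKKN}.
Ratio $2+\ep$ was obtained in time $|V|^{O(\tau/\ep)}$ in \cite{FSS},
and in \cite{NV} in fixed-parameter time in the number of optimum
components with a negative node. The latter paper asks whether ratio
$4$, or one more than the ratio for rooted Quota Tree, is possible in
time $O^*(3^\tau)$. With randomization allowed, Theorem~\ref{t:main}
answers this in polynomial time for every Quota Tree ratio above $1$.
The classical ratio for both Steiner Forest \cite{GW} and $k$-MST
\cite{Garg} is $2$. It was beaten only recently, by separate arguments
for the two problems \cite{AGHJM,GT,GHJMY}.

\medskip\noindent
{\bf An application.}
Binary charges let us impose any number of equations on the components.
These include prescribed pairs to be connected.

\begin{corollary}
Theorem~\ref{t:main} still holds if every component $C$ must also
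satisfy $a_i(C)=0$ for given integer vectors $a_1,\ldots,a_d$ on $V$.
\end{corollary}
\begin{proof}
Feasibility gives $a_i(V)=0$. Use charges $b+\sum_iB^ia_i$, where $B$
exceeds the sum of the absolute values of all entries. A feasible forest
has $a_d(C)\ge0$ for every component, hence $a_d(C)=0$. Continue with
$a_{d-1},\ldots,a_1,b$.
\end{proof}

\medskip\noindent
{\bf Convex export costs.}
The algorithms for $k$-MST put one price on supply. In GP2P, a node set
that the optimum serves separately may need another price. Its moat
should stop growing when it has paid for a separate solution, and finding
that solution is again a GP2P problem. To control this recursion we work
with a more general kind of node.

\begin{definition}
A {\bf convex instance} is a complete graph with non-negative edge costs.
Each node $v$ has a bounded closed interval $I_v$ with integer right end
$u_v$, and a convex, non-decreasing, piecewise linear function $h_v\ge0$
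on $I_v$. A {\bf solution} is an edge set $F$ with {\bf exports}
$q_v\in I_v$ such that $q(C)\ge0$ for every component $C$. It costs
$c(F)+h(q)$, where $h(q)=\sum_vh_v(q_v)$. It is {\bf $\beta$-approximate}
if its cost is at most $\beta c(F^*)+h(q^*)$ for every solution $(F^*,q^*)$.
\end{definition}

A GP2P node has $I_v=\{b(v)\}$ and $h_v=0$. It is a {\bf supplier} if
$b(v)\ge0$. All other nodes of a convex instance are {\bf terminals},
and $T$ is their set. Write $\mst(A)$ for the cost of a minimum spanning
tree on $A$. For $K\ge1$, an instance is {\bf $K$-sparse} if its costs
form a metric and $\mst(A)\le K\,\diam(A)$ for all $A\subs T$. Suppliers
are unrestricted.

\begin{theorem} \label{t:sparse}
For fixed $K$ and $\ep>0$, a $(2+\ep)$-approximate solution of a feasible
$K$-sparse convex instance can be found in deterministic polynomial time.
\end{theorem}

We replace a region that violates sparsity by one node, whose function
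estimates the cost of exporting any amount from the region. Export costs
have coefficient one in the guarantee, so the ratio does not deteriorate
when regions are nested.

\begin{theorem} \label{t:light}
Fix $\ep>0$ and consider GP2P on a metric with distances in
$\{1,\ldots,L\}$. A solution of expected cost at most
$(2+\ep)\opt+\ep\,\mst(T)$ can be found in time polynomial in $L$ and
the input length.
\end{theorem}

Both theorems use the Lagrangian step of Section~\ref{s:lagrange}.
They are proved in Sections~\ref{s:sparse} and~\ref{s:dense}.
Section~\ref{s:main} removes the term $\mst(T)$.

\medskip\noindent
{\bf Sources of the techniques.}
Moat growing and pruning come from \cite{GW}. Guessing a few nodes close
to the whole solution comes from Arora and Karakostas \cite{AK}. Passing
between two pruned trees by single changes is due to Garg \cite{Garg};
see \cite{GHJMY} for a version with guessed nodes, and \cite{CGLSS} for
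a walk between Lagrangian solutions for $k$-median. Splitting off dense
regions was used in doubling metrics in \cite{BGK,CHJ}.
Section~\ref{s:main} starts from the algorithm of \cite{ZX} and the
clustering of Bateni, Hajiaghayi, and Marx \cite{BHM}, and it charges
uncrossed regions as in \cite{ZX}.

\section{Properties of trees and packings} \label{s:prelim}

An edge set $F$ {\bf crosses} $S$ if the set $\delta_F(S)$ of its edges
with exactly one end in $S$ is nonempty. Its edges inside $S$ form $F[S]$.
Adding edges preserves feasibility, so a metric edge can always be
replaced by a path. In a metric, $\mst(A)$ is at most twice the cost of
any connected graph containing $A$.

Given numbers $y_S\ge0$, the {\bf load} of an edge is the sum of $y_S$
over the sets it crosses. We call $y$ a {\bf packing} if no load exceeds
the edge cost. Then
\begin{equation} \label{eq:pack}
\sum_S y_S|\delta_F(S)|\le c(F)\qquad\text{for every edge set }F.
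\end{equation}
Put $y[S]=\sum_{S'\subs S}y_{S'}$.

\begin{lemma} \label{l:tree}
Let $r>0$. In a tree of cost $L$ one can find
\begin{enumerate}[(i)]
\item at most $L/r$ nodes whose deletion leaves components of cost at most $r$, and
\item at most $1+L/r$ edge-disjoint subtrees, each of cost at most $2r$,
that cover all nodes.
\end{enumerate}
\end{lemma}
\begin{proof}
Root the tree and take a deepest node $v$ whose subtree costs more than
$r$. For (i), select $v$ and discard its subtree. For (ii), call a
child's subtree together with its edge to $v$ a branch. If a branch costs
more than $r$, output the child's subtree and discard the branch.
Otherwise output and discard branches of total cost in $(r,2r]$, keeping
$v$. Each round removes cost more than $r$. Repeat until cost at most $r$
remains.
\end{proof}

\section{The Lagrangian step} \label{s:lagrange}

Fix an integer $k\ge4$, put $\ga=1/k$, and fix $\al\ge0$ and $D\ge1$.
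Consider a convex instance on $n$ nodes, with a node set $P$, a number
$\rho>0$, and a tree $Q$. We use two assumptions.

\smallskip\noindent
{\bf Assumption 1.} Every node outside $P$ has an edge of cost at most
$\rho$ to $P$. Some node of $P$ has an edge of cost at most $D\rho$ to
every other node.\\
{\bf Assumption 2.} $Q$ meets $P$, and $T\subs V(Q)\subs T\cup P$.
Every component of $Q-P$ costs at most $\rho$.

\smallskip
A set $S$ is {\bf small} if $S\cap P=\empt$ and $|\delta_Q(S)|\le k$.
Its terminals then lie in at most $k$ subtrees of $Q[S]$, each of cost at
most $\rho$. So they can be joined to $P$ at cost $2k\rho$. In an
{\bf $x$-solution}, $P$ lies in one component of export at least $x$,
and all other components have non-negative export. Constants in $O(\rho)$
depend only on $k$ and $\al$.

\begin{theorem} \label{t:lagrange}
Suppose Assumptions 1 and 2 hold. Suppose a deterministic polynomial-time
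oracle returns a $(2+\al)$-approximate solution of the instance induced
by any feasible small set, with the edge costs multiplied by any given
positive factor. Given $x\le u(V)$, one can find in polynomial time an
$x$-solution $(F,q)$ and a non-decreasing affine function $\ell$ such that
\begin{align}
c(F)+h(q)&\le\ell(x)+O(\rho), \label{eq:primal}\\
\ell(x^*)&\le h(q^*)+(2+12\ga)c(F^*)+(1+4\ga)\al\,c(F^*_0)+3\ga\,c(Q)
\label{eq:dual}
\end{align}
for every $x^*$ and every $x^*$-solution $(F^*,q^*)$. Here $F^*_0$
consists of the components of $F^*$ that avoid $P$. Without an oracle,
the same holds with the last two terms of \eqref{eq:dual} replaced by
$3c(Q)$.
\end{theorem}

Inequality \eqref{eq:dual} holds for all $x^*$, and not only for the
target $x$. This will make the functions in Section~\ref{s:dense} convex.

\subsection{Closing a small set}

A {\bf plan} for a small set $S$ consists of exports on $S$ and of edges
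that lie inside $S$ or go from $S$ to $P$. A node of $S$ is {\bf used} if
it is a terminal or is connected by the plan to a terminal or to $P$.
The {\bf yield} is the total export of the used nodes. A plan is a
{\bf closing} if all its components have non-negative export after $P$
is contracted to a node of export zero. A closing has non-negative yield.

\begin{lemma} \label{l:mix}
Let $(F_1,q_1)$ and $(F_2,q_2)$ be plans for $S$ with yields $e_1,e_2$,
and let $0\le\omega\le1$. One can find a plan with exports
$(1-\omega)q_1+\omega q_2$ that joins all terminals of $S$ to $P$, has
yield at least $(1-\omega)e_1+\omega e_2$, and has edge cost at most
$c(F_1)+(1+\ga)\omega c(F_2)+10k\rho$.
\end{lemma}
\begin{proof}
Buy $F_1$ and a set $J$ of cost at most $2k\rho$ joining the terminals
to $P$. It remains to collect an $\omega$-fraction of the supply used
only by the second plan. With $P$ contracted, $J\cup F_2$ contains a tree
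of cost $L\le c(F_2)+2k\rho$ through this supply. Apply
Lemma~\ref{l:tree}(ii) with $r=k\rho$, give each subtree an edge to $P$,
and assign each of these suppliers to one subtree. Each subtree now costs
at most $2k\rho+\rho$, and their total is at most $(1+\ga)L+\rho$. Buy them
in decreasing order of supply per cost until enough is collected. All but
the last cost together at most an $\omega$-fraction of the total.
\end{proof}

The first plan is paid for in full, so we need closings with small edge cost.

\begin{lemma} \label{l:close}
For a small set $S$, a polynomial-time procedure returns either a closing
of edge cost $O(\rho)$ or nothing. Let $\kappa(S)$ be its total cost, or
$\infty$. Every solution $(F^*,q^*)$ on $S$ with $c(F^*)\le k\rho$ satisfies
$\kappa(S)\le(1+2\ga)(2+\al)c(F^*)+h(q^*)$.
\end{lemma}
\begin{proof}
Return nothing if $u(S)<0$. Put $B=(2+\al)k\rho$,
$z=(2+\al)c(F^*)\le B$, and $h^*=h(q^*)$. Call the oracle with factors
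$\mu_i=(1+2\ga)2^i$, $i=0,1,\ldots$, up to the first $i$ with
$\mu_iB\ge\sum_{v\in S}h_v(u_v)$. The edge costs $c_i$ and export costs
$h_i$ of its answers satisfy
\[
\mu_ic_i+h_i\le\mu_iz+h^*.
\]
Take the first $i$ with $c_i\le9kB$, or return nothing if there is none.
If $(F^*,q^*)$ exists, the last answer has $c_i\le2B$, so $i$ exists.
If $i=0$, return answer $i$, which costs at most $\mu_0z+h^*$. Do the same
if $c_i\ge B$, since then $c_i+h_i\le z+h^*+(\mu_i-1)(z-c_i)\le z+h^*$.

Otherwise apply Lemma~\ref{l:mix} to answers $i$ and $i-1$, in this
order, with $\omega=9kB/c_{i-1}<1$. The result is a closing of edge cost
at most $(1+\ga)9kB+6B$. By convexity, its export cost is at most
\[
h^*+2\mu_{i-1}B-\omega\mu_{i-1}c_{i-1}\le h^*-(1+2\ga)(9k-2)B.
\]
The sum of these two bounds is $h^*+(4\ga-1)B\le h^*$.
\end{proof}

Put $\kappa(S)=\infty$ if $S$ is not small. Without an oracle, only the
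small sets with no terminal get a closing, namely the empty one.

\subsection{Averaged moat growth}

Fix a price $\la\ge0$. Let $q_v$ be the largest minimizer of
$h_v(q)-\la q$, and let $g_v$ be the minimum. A set $S$ should stop
growing when
\[
\sigma(S)=\kappa(S)-g(S)-2y[S]
\]
reaches zero. As $\kappa$ need not be subadditive, ordinary moat growth
with this rule can be discontinuous in $\la$. We therefore average over
the tolerance with which an edge counts as tight.

Put $\eta=\rho/(100n^3)$. Start with $y=0$ and $s(e)=c_e$ for every edge.
For $\theta\in[\eta,2\eta]$, a {\bf $\theta$-component} is a component of
$\{e:s(e)\le\theta\}$. It is {\bf active} if it differs from $V$ and
$\sigma(S)>\theta$. Probabilities below refer to a uniform $\theta$ and
are computed exactly. Let $a_t(S)$ be the probability that $S$ is an active
$\theta$-component at step $t=0,1,\ldots$ The step lasts $\eta/2$ time units
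and makes two simultaneous updates.
\begin{itemize}
\item Increase every $y_S$ by $\frac\eta2a_t(S)$.
\item Decrease $s(e)$, but not below zero, by $\frac\eta2$ times the
expected number of active $\theta$-components $S$ such that either $e$
crosses $S$, or $e$ lies in $S$ and $s(e)\le\theta$.
\end{itemize}
We perform $t^*=\lceil2(D+2)\rho/\eta\rceil$ steps, and put
$\Psi=g(V)+2\sum_Sy_S$. The growth of $S$ in a step is {\bf stable} if
$S$ is then a $\theta$-component for every $\theta$.

\begin{lemma} \label{l:growth}
The final $y$ is a packing. An edge with final value $s(e)\le2\eta$ has
load at least $c_e-2\eta$. The total unstable growth is at most $n^2\eta$.
\end{lemma}
\begin{proof}
An edge receives load only while $s(e)>\eta$. In such a step $s(e)$ falls
by at least the new load and by at most $\eta$. While $s(e)>2\eta$, it
falls by exactly the new load. This proves the first two claims.

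Suppose $S$ grows unstably. Either it is crossed by an edge $e$ with
$\eta<s(e)\le2\eta$, or the least threshold at which $S$ is connected
equals $s(e)\in(\eta,2\eta]$ for an edge $e$ inside $S$. In both cases
$S$ is counted in the decrease of $s(e)$ whenever it is active. Charge
its growth to $e$. Each edge is charged at most $2\eta$.
\end{proof}

A {\bf schedule} consists of edge sets $E_0\subs\cdots\subs E_{t^*}$,
whose edges have final value $s(e)\le2\eta$, and a family $\DD$ of
{\bf dead} sets with final value $\sigma(S)\le4\eta$. Dead sets are small
and have closings. The components of the graphs $(V,E_t)$ are its
{\bf clusters}. They form a laminar family. The {\bf defect} of the
schedule is
\[
\frac\eta2\sum_{t<t^*}\bigg(
\sum_{S\text{ not a component of }E_t}a_t(S)\ +
\sum_{\substack{S\text{ a component of }E_t\\ S\notin\DD,\ S\ne V}}
\bigl(1-a_t(S)\bigr)\bigg).
\]
It is {\bf valid} if its defect is at most $\rho/(2n)$. In the
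{\bf $\theta$-schedule}, $E_t$ consists of the edges with $s(e)\le\theta$
after $t$ steps, and $S$ is dead if finally $\sigma(S)\le2\theta$. Call
$\theta$ {\bf good} if this schedule has defect at most $6n^2\eta$.

\begin{lemma} \label{l:good}
A uniform $\theta$ is good with probability at least $2/3$. In a valid
schedule, $E_{t^*}$ is connected, and from time $2\rho$ on every component
meets $P$.
\end{lemma}
\begin{proof}
A set other than $V$ that is not dead in some $\theta$-schedule always has
$\sigma>2\eta$, so it is active whenever it is a component. Hence the
expected contribution of $S$ to each of the two inner sums is at most
$a_t(S)$, and is zero if its growth is stable. The expected defect is at
most $2n^2\eta$, and Markov's inequality applies.

If $p\in P$ and $v$ lie in different components of $E_t$, then the clusters
of $p$, which are not dead, have put load at least $t\eta/2-\rho/2$ on
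$pv$. The second claim follows from Assumption~1.
\end{proof}

\begin{lemma} \label{l:dual}
Every $x^*$-solution $(F^*,q^*)$ satisfies
\[
\Psi+\la x^*\le h(q^*)+(2+8\ga)c(F^*)+(1+2\ga)\al\,c(F^*_0)+2\ga\,c(Q)+O(\rho).
\]
Without an oracle, $\Psi+\la x^*\le h(q^*)+2c(F^*)+2c(Q)+O(\rho)$.
\end{lemma}
\begin{proof}
Let $\LL$ be the laminar family of sets that have some stable growth.
Let $\GG$ consist of the maximal sets among those $S\in\LL$ that are small,
are not crossed by $F^*$, and have $c(F^*[S])\le k\rho$. Let $F'\subs F^*_0$
be the edges inside these sets. Just after the last stable growth of $S$
we have $\sigma(S)\ge0$. Later $y[S]$ increases only by unstable growth.
Thus Lemmas~\ref{l:close} and~\ref{l:growth} give
\[
\sum_{S\in\GG}\bigl(g(S)+2y[S]\bigr)\le
(1+2\ga)(2+\al)c(F')+\sum_{v\in\bigcup\GG}h_v(q^*_v)+2n^2\eta.
\]
Every other node has $g_v\le h_v(q^*_v)-\la q^*_v$, and their exports
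$q^*_v$ sum to at least $x^*$.

It remains to bound the stable growth of sets not contained in a member of
$\GG$. Those crossed by $F^*$ are not crossed by $F'$, so by \eqref{eq:pack}
they contribute at most $c(F^*)-c(F')$. An uncrossed set either contains
$P$ or avoids it. By Lemma~\ref{l:good}, applied to a good $\theta$, it
grows stably only before time $2\rho$. The sets containing $P$ therefore
contribute at most $2\rho$. Those with $|\delta_Q(S)|>k$ contribute at most
$\ga c(Q)$. The rest have $c(F^*[S])>k\rho$. At most $c(F^*)/(k\rho)$ of
them grow stably at once, so they contribute at most $2\ga c(F^*)$.
Doubling these contributions and adding proves the first bound.

Without an oracle, let $\GG$ consist of the maximal uncrossed members of
$\LL$ that avoid $T\cup P$. An uncrossed set that avoids $P$ and contains a
terminal is crossed by $Q$. Such sets contribute at most $c(Q)$.
\end{proof}

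\subsection{Pruning and interpolation}

Given a valid schedule, let $H$ be the spanning tree built by Kruskal's
algorithm, taking edges in order of their first appearance and breaking
ties by a fixed order. Every cluster induces a subtree of $H$. Start with
$U=V$. A dead cluster $S$ is {\bf pendant} if exactly one edge of $H[U]$
crosses it, and {\bf pruning} it replaces $U$ by $U\sem S$. The graph
$H[U]$ remains a tree containing $P$. A pendant cluster stays pendant as
long as it meets $U$. So complete pruning ends at the same set in every
order. For a good $\theta$, call this set $U_\theta$.

A set $U$ reached by pruning is {\bf admissible} if at most four of its
nodes can be marked so that every pendant cluster contains a marked node.
Further pruning preserves admissibility. Indeed, when $S$ is pruned, move
its marks to the outer end $z$ of the edge crossing it. A cluster that
still meets $U$ and avoids $z$ is disjoint from $S$, so it keeps its degree
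and its marks.

\begin{lemma} \label{l:prune}
Let $U$ be admissible for a valid schedule. Take $H[U]$, the exports $q_v$
on $U$, and the closings of the maximal pruned clusters. This is a
$q(U)$-solution of cost at most $\Psi+\la q(U)+O(\rho)$.
\end{lemma}
\begin{proof}
Let $\deg S$ count the edges of $H[U]$ crossing $S$. By Lemma~\ref{l:growth},
\[
c(H[U])\le2n\eta+\frac\eta2\sum_t\sum_Sa_t(S)\deg S.
\]
Terms in which $S$ is not a component of $E_t$ contribute at most $n$ times
the defect. Now contract the components of $E_t$ in $H[U]$. We get a tree,
and since $0\le a_t\le1$, its nodes satisfy
\[
\sum_Sa_t(S)(\deg S-2)\le\sum_{S:\,\deg S=1}\bigl(1-a_t(S)\bigr).
\]
Over all steps, the leaves that are not dead contribute at most the defect.
Dead leaves contain marked nodes and occur only before time $2\rho$, so
they contribute at most $8\rho$. Hence
$c(H[U])\le2\sum_{S\cap U\ne\empt}y_S+O(\rho)$. The exports on $U$ cost
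$g(U)+\la q(U)$. The maximal pruned clusters partition $V\sem U$, and each
has $\kappa(S)\le g(S)+2y[S]+4\eta$.
\end{proof}

\begin{lemma} \label{l:walk}
Suppose that $q(U_\theta)<x$ for one good $\theta$ and $q(U_\theta)\ge x$ for
another. Then one can find an $x$-solution $(F,q')$ with
\begin{equation} \label{eq:goal}
c(F)/(1+\ga)+h(q')\le\Psi+\la x+O(\rho).
\end{equation}
\end{lemma}
\begin{proof}
Let the two values be $\theta_1<\theta_2$. Start from the
$\theta_1$-schedule. One at a time, declare dead those of its clusters that
are dead for $\theta_2$, and then adopt the whole dead family of $\theta_2$.
Next, for $t=t^*,\ldots,0$, add the missing edges of the $\theta_2$-schedule
to $E_t$ one at a time. Every intermediate schedule has defect at most
$12n^2\eta+n\eta$, and so is valid.

Consider one change. If a cluster is declared dead, mark one of its nodes.
If an edge $e$ is added, then $H$ stays the same or becomes $H+e-f$. Mark
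the ends of $e$ and of $f$. The dead clusters without marks are the same in
both schedules and are crossed by the same tree edges. Prune only these,
for as long as possible. The remaining set contains all marks, and hence
the cycle on which $e$ replaces $f$. It is therefore connected in both
trees and admissible for both schedules. From it we can finish pruning in
either schedule.

We obtain a sequence of admissible sets from $U_{\theta_1}$ to
$U_{\theta_2}$, of polynomial length, in which neighbors differ by one
pruning. For some neighbors $U$ and $U'=U\sem S$ and some $\omega\in[0,1]$,
we have $(1-\omega)q(U')+\omega q(U)=x$. Their solutions in
Lemma~\ref{l:prune} differ only on $S$ and on the tree edge crossing it.
Apply Lemma~\ref{l:mix}. The first plan is the closing of $S$. The second
is the part on $S$ of the solution for $U$, with that tree edge replaced by
an edge of cost at most $\rho$ to $P$. Its yield is at least $q(U\cap S)$.
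The mixed plan has yield at least $\omega q(U\cap S)=x-q(U')$, so it gives
an $x$-solution. The closing has edge cost $O(\rho)$. Thus \eqref{eq:goal}
follows by averaging the two bounds of Lemma~\ref{l:prune}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lagrange}]
We first find a price and an $x$-solution satisfying \eqref{eq:goal}.
At each step at most $2n$ sets are $\theta$-components for some $\theta$.
The edge sets and dead clusters of the $\theta$-schedule change only at
polynomially many {\bf breakpoints}, namely the values taken by $s(e)$ and
the final values $\sigma(S)/2$ of these sets. So all good $\theta$ can be
examined. Call $\la$ {\bf low} if they all give $q(U_\theta)<x$, and
{\bf high} if they all give $q(U_\theta)\ge x$. If we meet a price that is
neither, Lemma~\ref{l:walk} finishes. If $0$ is high, Lemma~\ref{l:prune}
finishes.

Let $\Lambda$ be the least integer exceeding all slopes of the $h_v$ and
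also $\sum_vh_v(u_v)+nt^*\eta+4\eta$. At price $\Lambda$ we have $q_v=u_v$.
A dead set satisfies $0\le\kappa(S)<\Lambda-\Lambda u(S)$, so $u(S)\le0$ by
integrality. Thus $q(U_\theta)\ge u(V)\ge x$, and $\Lambda$ is high. Bisect
between a low price $\la^-$ and a high price $\la^+$.

The values of $\theta$ for which a given $S$ is an active component form an
interval. Its ends are obtained from $\eta$, $2\eta$, $\sigma(S)$, and the
numbers $s(e)$ by taking maxima and minima. Since $\kappa$ does not depend
on the price, one step multiplies the distance
\[
\max_e|s^+(e)-s^-(e)|+\sum_S|y^+_S-y^-_S|+\sum_v|g^+_v-g^-_v|
\]
between the two runs by $O(n)$ at most. After polynomially many bisections,
the two $\theta$-schedules therefore have the same edge sets and dead
clusters unless $\theta$ is very near a breakpoint, an event of probability
less than $1/3$. By Lemma~\ref{l:good}, some $\theta$ is good for both runs
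and gives the same $U$. As $q^-(U)<x\le q^+(U)$, a convex combination of
$q^-$ and $q^+$ has export exactly $x$ on $U$. For close enough prices it
minimizes $\sum_{v\in U}(h_v(q_v)-\la^+q_v)$ up to $\rho$. Using it in
Lemma~\ref{l:prune} proves \eqref{eq:goal} at price $\la^+$.

Finally, run this procedure with $\rho$ and all edge costs multiplied by
$1+\ga$. Put $\ell(z)=\Psi+\la z-C\rho$, where $C\rho$ bounds the error
term in Lemma~\ref{l:dual}. Then \eqref{eq:goal} gives \eqref{eq:primal},
and Lemma~\ref{l:dual} gives \eqref{eq:dual}.
\end{proof}

The slope of $\ell$ is a dyadic rational. For $\rho\ge1$, its bit length
is polynomial in $n$ and in the logarithms of $\Lambda$ and of the largest
possible $|q_v|$. It does not depend on the precision of the $h_v$.

\section{Sparse instances} \label{s:sparse}

Consider a $K$-sparse instance with metric $d$ and $T\ne\empt$, and fix any
solution $(F^*,q^*)$. We may assume that $F^*$ is a forest and that its
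components without terminals have no edges. Its components with terminals
are {\bf blocks}, and a {\bf piece} is the node set of a nonempty union of
blocks. The {\bf size} of a piece $X$ is
\[
m(X)=c(F^*[X])+\diam(X\cap T).
\]
Let $d_X$ be the shortest-path distance in the complete graph on $X$ after
its blocks are contracted. For fixed $0<\beta\le1/3$, call $X$ {\bf tight}
if its $d_X$-diameter is at most $\beta m(X)$. In a tight piece, a few cheap
edges added to $F^*$ connect any few nodes, and these can serve as $P$.
We first show that a dynamic program can separate tight pieces.

\subsection{A polynomial family of subinstances}

\begin{lemma} \label{l:family}
For fixed $K$ and $\beta$, one can compute in polynomial time a family
$\YY$ of node sets such that the following holds for every $F^*$. There is
a binary tree of pieces in which the root contains all blocks, each inner
piece is partitioned by its children, and all leaves are tight. Each of its
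pieces $X$ lies in a set $Y(X)\in\YY$ with the same terminals. The sets of
two siblings are disjoint subsets of the set of their parent.
\end{lemma}
\begin{proof}
Put $\nu=\beta/72$, and let $\pi(v)$ be a nearest terminal to $v$. By
Lemma~\ref{l:tree}, a block $H$ is covered by at most $1+2/\nu$ balls of
radius $\nu c(H)$ centered in $H$. Let $\hat H$ be their union. Fix a minimum
spanning tree on $T$.

We define {\bf items}, each with a weight and a support in $T$. An edge $e$
of the spanning tree has weight $c_e$, and its support is its two ends. A
block $H$ has weight $c(H)$ and support $\pi(\hat H)$. This support contains
the terminals of $H$ and lies within distance $2(1+\nu)c(H)$ of any one of
them. Thus an item of weight $w$ has a support of diameter at most $6w$.
The tree edges inside a piece $X$ belong to a minimum spanning tree on
$X\cap T$. By sparsity, the items supported inside $X$ have total weight at
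most $Km(X)$. An item is {\bf live} for $X$ if its support meets both $X$
and its complement, and its weight is at most $m(X)/\nu$. We keep the number
of live items of each piece at most a constant $N$. The root has none.

\smallskip\noindent{\bf Splitting.}
Let $X$ have $d_X$-diameter $W>\beta m(X)$, and let $\phi$ be the
$d_X$-distance from one end of a diameter. For each live item fix a terminal
of its support in $X$. Split $X$ into $\{\phi<z\}$ and $\{\phi>z\}$, where
$z\in[W/3,2W/3]$ satisfies the following.
\begin{enumerate}[(a)]
\item At most $72K/\beta$ items supported inside $X$ are {\bf cut}, that
is, have support on both sides.
\item $|\phi(H)-z|>3\nu c(H)$ for every block $H$ in $X$.
\item $|\phi(t)-z|\ge\beta m(X)/(24N)$ for each fixed terminal $t$.
\end{enumerate}
A uniform $z$ cuts an item of weight $w$ with probability at most
$18w/(\beta m(X))$. So (a) fails with probability at most $1/4$. Each of
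(b) and (c) excludes a set of measure at most $\beta m(X)/12<W/12$. Hence
$z$ exists.

\smallskip\noindent{\bf Counting live items.}
Let $X_0\supset\cdots\supset X_r$ be a path from the root, with sizes $m_i$.
For any $m$, at most $1+6K/\beta$ indices $i<r$ have $m/2<m_i\le m$.
Indeed, each of these splits discards a terminal at distance more than
$\beta m/6$ from all that remains. These terminals are pairwise that far
apart and have diameter at most $m$, so sparsity bounds their number.

Every live item of $X_r$ was cut when some $X_i$ was split. Let $A$ be one
with the least $i$, and let $B$ be another, cut at an index $j>i$. Then $A$
is live for $X_j$. Its fixed terminal there is within
$6m_r/\nu+m_r+6m_r/\nu\le13m_r/\nu$ of the whole support of $B$, which lies
on both sides of $z$. By (c), $m_r\le m_j\le312Nm_r/(\beta\nu)$. The number of
live items of $X_r$ is therefore at most
\[
\frac{72K}\beta\left(1+\Bigl(1+\frac{6K}\beta\Bigr)
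\Bigl(1+\log_2\frac{312N}{\beta\nu}\Bigr)\right).
\]
This is at most $N$ for a large enough constant $N$.

\smallskip\noindent{\bf The sets.}
By (b), blocks $H,H'$ separated by a split are at distance more than
$3\nu(c(H)+c(H'))$, so $\hat H\cap\hat H'=\empt$. Let $Y(X)$ consist of the
nodes $v$ with $d(v,T)\le m(X)$ that either lie in $\hat H$ for a block $H$
of $X$, or lie in no $\hat H$ and have $\pi(v)\in X$. These sets have the
required inclusions, terminals, and disjointness.

Let $B^+$ and $B^-$ be the unions of $\hat H$ over the live blocks inside
and outside $X$, respectively. We claim that
\[
Y(X)=\{v:d(v,T)\le m(X)\}\cap
\Bigl(\bigl(\pi^{-1}(X\cap T)\cup B^+\bigr)\sem B^-\Bigr).
\]
It suffices to consider $v\in\hat H$ with $d(v,T)\le m(X)$, where exactly one
of $H$ and $\pi(v)$ lies in $X$, and to show that $H$ is live. If $H$ lies in
$X$, then $c(H)\le m(X)$. Otherwise $3\nu c(H)<d(H,X)\le\nu c(H)+m(X)$. In
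both cases $c(H)\le m(X)/\nu$.

Finally, take $t\in X\cap T$. The path from $t$ to another terminal of $X$
in the minimum spanning tree has no edge longer than $m(X)$. Hence $X\cap T$
consists exactly of the terminals whose path from $t$ has no edge longer than
$m(X)$ and has an even number of live edges. So $Y(X)$ is determined by $t$,
the position of $m(X)$ among the distances, at most $N$ tree edges, and
$O(N/\nu)$ balls. Let $\YY$ contain all sets with such a description.
\end{proof}

\subsection{A recursion of constant depth}

\begin{proof}[Proof of Theorem~\ref{t:sparse}]
Assume $\ep\le1$ and put $J=\lceil6K/\ep\rceil$. For $j=1,\ldots,J$ we
construct a polynomial-time algorithm $\mathcal A_j$ whose output on every
$K$-sparse instance is $(2+\al_j)$-approximate, where
\[
\al_j=3K/j+C_0j\ga K
\]
for an absolute constant $C_0$. Choose $\ga\le\ep/(2C_0JK)$. Then
$\al_j\le4K$ and $\al_J\le\ep$. Choose $\ga'\le1$ so that the term $O(\rho)$
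in \eqref{eq:primal} is at most $\ga\rho/\ga'$ for all $\al\le4K$. Put
$p=3+6K/\ga'$, $\beta=\ga/p$, and $D=1+2/\ga'$.

\smallskip\noindent{\bf The algorithm.}
For $Y\in\YY$, in increasing order of the number of terminals, store the
cheapest of the following solutions on $Y$. Omitted suppliers stay isolated.
\begin{itemize}
\item The best solution without edges, if there is one.
\item The union of the stored solutions of two disjoint subsets of $Y$ in
$\YY$ that partition its terminals into nonempty parts.
\item The outputs of Theorem~\ref{t:lagrange} with $x=0$, both without an
oracle and, for $j>1$, with oracle $\mathcal A_{j-1}$. Here $Q$ is a minimum
spanning tree on $Y\cap T$, $P$ is any set of at most $p$ nodes of $Y$, and
$\rho$ is a power of two. We omit the suppliers farther than $\rho$ from $P$,
and skip choices that violate the hypotheses.
\end{itemize}
Only polynomially many values of $\rho$ will be needed. Sparsity survives
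restriction and scaling, so $\mathcal A_{j-1}$ is a legitimate oracle. Return
the best stored solution that contains all terminals.

\smallskip\noindent{\bf A tight piece.}
By Lemma~\ref{l:family}, it suffices to bound the cost stored at $Y(X)$ for
a tight piece $X$. Write $m=m(X)$, $c^*=c(F^*[X])$, $\Delta=\diam(X\cap T)$,
and let $h^*$ be the export cost of $q^*$ on $X$. If $m=0$, no edge is needed.
Otherwise tightness gives $\Delta\le\beta m+c^*$, and so $m\le3c^*$.

Take $\ga'm/2<\rho\le\ga'm$. We have $c(Q)\le K\Delta$, and $Q\cup F^*[X]$ is
a connected graph on $X$ of cost at most $Km$. By both parts of
Lemma~\ref{l:tree}, some $P\subs X$ of size at most $p$ is within distance
$\rho$ of all of $X$, leaves components of cost at most $\rho$ in $Q-P$, and
contains two terminals at distance $\Delta$. Since $\diam(X)\le m$, both
assumptions hold.

By tightness, edges of total cost at most $p\beta m=\ga m$ extend $F^*[X]$ to
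a $0$-solution. Its component containing $P$ costs at least $\Delta$, so its
other components cost at most $c^*+\ga m-\Delta$. Without an oracle,
Theorem~\ref{t:lagrange} gives cost at most
\[
h^*+2c^*+3K\Delta+O(\ga K)c^*,
\]
which proves the claim for $j=1$. With oracle $\mathcal A_{j-1}$ it gives at most
\[
h^*+2c^*+\al_{j-1}(c^*-\Delta)+O(\ga K)c^*.
\]
The hidden constants are absolute. Average the two bounds with weights $1/j$
and $(j-1)/j$. The terms $3K\Delta/j$ cancel, and we get at most
$h^*+(2+\al_j)c^*$.
\end{proof}

\section{Replacing dense regions} \label{s:dense}

We prove Theorem~\ref{t:light}. Fix a small $\ga=1/k$, then an even integer
$R$ with $\ln(R/8)\ge40/\ga$, and then a large constant $K$. Put $r_j=R^j$.
Here $n$ is the number of original nodes.

\subsection{Regions and cores}

We maintain a {\bf current instance} with an integer metric $d$. Its nodes
are original nodes and {\bf markets}. A market is a terminal that stands for
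a set of original nodes, one of which is its representative. An original node
represents itself. We also maintain a partition of the original nodes into
{\bf zones}, initially singletons, such that each market lies in one zone.
Let $d_j$ be the original metric with the zones contracted, at the start of
level $j$. We will always have $d_j\le d$. Level $j=0,1,\ldots$ proceeds as follows.
\begin{enumerate}
\item A current terminal is {\bf dense} if the terminals within distance $r_j$
of it have $\mst>Kr_j$. Take a maximal set of dense terminals, the
{\bf centers}, at pairwise distance more than $4r_j$. Let $\phi$ be the
$d_j$-distance from the centers.
\item Take the $d_j$-balls of radius $r_{j+1}$ around the centers, and merge
intersecting ones. Each resulting set is a new zone.
\item Choose an integer $t\in[4r_j,r_{j+1}/2]$ with probability proportional
to $1/t$. In each new zone, the current nodes with $\phi\le t$ form a
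{\bf region} $M$.
\item The {\bf local instance} of $M$ has these nodes with their current
distances, and a root of charge zero joined to each at cost $4t$. Let $Q_M$
be a minimum spanning tree on its terminals and the root, let $w_M$ be its
cost, and put $\rho_M=kr_{j+1}$. Let $P$ consist of the root and the nodes
given by Lemma~\ref{l:tree}(i) for $Q_M$ and $r=\rho_M$. Lower the costs
between the root and these nodes to zero.
\item Replace each region by a market. An edge leaving the region becomes an
edge at the market, and its cost increases by $4t$. Take the metric closure.
\end{enumerate}
Assumptions 1 and 2 hold in each local instance, with $D=1$. We stop after
the first level $j$ that leaves diameter at most $r_j$. Once $r_j\ge L$, any
region contains all nodes. So there are $O(1+\log L)$ levels, and distances
are $O(L)$. Each region has at least two terminals, so there are fewer than
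$n$ markets.

\begin{lemma} \label{l:sparse}
The final instance is $2KR$-sparse. The small sets of each local instance
induce $K'$-sparse instances, for a constant $K'$.
\end{lemma}
\begin{proof}
Let $A$ be a set of at least two terminals that exist after level $j$, with
$\diam(A)\le r_j$. Take the least $i\ge0$ with $\diam(A)\le r_i$. A market of
level at least $i$ is at distance at least $16r_i$ from every other node. So
$A$ existed, with the same distances, at the start of level $i$. That level
put every dense terminal in a region. Hence the nodes of $A$ were not dense,
and $\mst(A)\le2Kr_i\le2KR\,\diam(A)$.

This proves the first claim. For a small set of a level-$j$ region, it handles
the terminal sets $A$ of diameter at most $r_{j-1}$. The others are covered by
$k$ trees of cost at most $\rho_M=kR^2r_{j-1}$. They satisfy
$\mst(A)\le2k\rho_M+k\,\diam(A)\le(2k^2R^2+k)\diam(A)$.
\end{proof}

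\begin{lemma} \label{l:centers}
A region $M$ of level $j$ with $z_M$ centers satisfies $z_Mr_j\le8w_M/K$.
\end{lemma}
\begin{proof}
The current balls of radius $2r_j$ around its centers are disjoint subsets of
$M$. Let $w$ be the cost of the edges of $Q_M$ that touch the ball of a center
$v$, before any costs are lowered. Consider the components of $Q_M$ in this
ball that come within $r_j$ of $v$. Each costs at least $r_j$ together with its
edge toward the root. Joining them to $v$ gives a connected graph of cost at
most $2w$. As $v$ is dense, $Kr_j<4w$. An edge touches at most two balls.
\end{proof}

\begin{lemma} \label{l:core}
One can buy edges of total cost at most $\sum_M(96R/K+\ga)w_M$ with the
following effect. When bought edges are free, each edge of a local instance
or of the final instance is realized by a path of no larger cost between the
representatives of its ends. A root has the representative of its market.
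\end{lemma}
\begin{proof}
Every zone gets a {\bf core}, a node set connected by bought edges. A singleton
is its own core. A zone formed at level $j$ also gets credit $4r_{j+1}$. It
spends this credit only once, when its core is joined to the core of the next
zone containing it. We show by induction that any node $v$ of such a zone can
be joined to its core at cost at most
\begin{equation} \label{eq:join}
\phi(v)+2r_j\le2r_{j+1}
\end{equation}
plus credits spent. Suppose that the cores of the subzones holding the centers
have been joined. Follow a $d_j$-shortest path from $v$ toward a nearest
center, up to the first subzone whose core has been joined. Buy its edges. In
each earlier subzone, join the entry and the exit to its core, using its
credit. In the last subzone join the entry, at cost at most $2r_j$. This proves
\eqref{eq:join}.

To create the core, start with that of the subzone holding one center. Join the
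representative of this center, and let it represent the new market. Order the
centers so that the ball of each meets that of an earlier one. The same
procedure joins their subzones along paths of $d_j$-length at most $2r_{j+1}$.
Apart from credits, this costs at most $4r_{j+1}z_M$.

While some original node of $M$ is farther than $4t$ from the core, with bought
edges free, join it. This costs more than $4t$, and by \eqref{eq:join} credits
cover all but $2t$. So it costs at most twice the credits spent. Then join the
representatives of the nodes of $P$. Apart from credits, this costs at most
$r_{j+1}w_M/\rho_M=\ga w_M$. All costs in steps 4 and 5 are now realized. In
total we pay at most $\sum_M(12r_{j+1}z_M+\ga w_M)$. Apply
Lemma~\ref{l:centers}.
\end{proof}

We follow an original edge through the levels. If both its ends lie in a
region, it moves to that local instance. If only one does, it stays in the
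current instance as in step 5, and we add the root edge of that end to the
local instance. This {\bf cut} increases the total cost by at most $8t$.

\begin{lemma} \label{l:cut}
The expected total cost of the edges derived from an original edge $e$ is at
most $(1+\ga)c_e$.
\end{lemma}
\begin{proof}
Condition on the earlier levels. Each value $t$ has probability at most
$\ga/(40t)$. At a level with $r_{j+1}<2c_e$, the edge is cut at most twice, so
its expected increase is at most $8r_{j+1}\ga/40$. These bounds sum to at most
$32c_e\ga/40$. At any other level, $e$ can be cut only if an end has
$\phi\le r_{j+1}/2$. Both ends then enter the same new zone, whatever $t$ is,
so $e$ is never cut later. At this level at most $c_e$ values of $t$ cut it,
and the expected increase is at most $8c_e\ga/40$.
\end{proof}

\subsection{The export cost of a market}

We define the functions from the lowest level up. Let $b(M)$ be the total
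charge of the original nodes in $M$, and put $B=\sum_v|b(v)|$. The market of
$M$ has interval $[-B,b(M)]$. For a multiple $x$ of $1/n$ in this interval,
Theorem~\ref{t:lagrange} gives an $x$-solution of the local instance and a line
$\ell_x$. We use $\al=\ga$, with the oracle supplied by Theorem~\ref{t:sparse}
and Lemma~\ref{l:sparse}. Round the constant term of $\ell_x$ down to an integer.

Apply \eqref{eq:dual} to the star at the root with all exports maximal. By
induction over the markets, all values $\ell_x(b(M))$ are at most a known
integer $i^*$ that is polynomial in $n$ and $L$. For each $i\in\{0,\ldots,i^*\}$
with $i\ge\ell_{-B}(-B)$, find by bisection a point $x_i$ such that
\[
\ell_{x_i}(x_i)\le i,\qquad\text{and}\qquad
x_i=b(M)\ \text{ or }\ \ell_{x_i+1/n}(x_i+1/n)>i.
\]
Bisection needs no monotonicity for this. Store the $x_i$-solutions. Let $h_M$
be the maximum of zero and all the lines computed. It is convex and
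non-decreasing. By the remark ending Section~\ref{s:lagrange}, its description
has polynomial length at every level.

\begin{lemma} \label{l:realize}
For every $q\in[-B,b(M)]$ there is a stored $x$-solution with $x>q-1/n$ and
cost at most $h_M(q)+O(\rho_M)$.
\end{lemma}
\begin{proof}
Take $i=\lceil h_M(q)\rceil$. Since the lines are non-decreasing, $x_i$ is
defined, and $x_i+1/n\le q$ would imply $h_M(q)>i$. The cost bound is
\eqref{eq:primal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:light}]
Find a $(2+\ga)$-approximate solution of the final instance. From the top level
down, expand each market by Lemma~\ref{l:realize}, using the export assigned to
it. Realize all chosen edges by Lemma~\ref{l:core}.

\smallskip\noindent{\bf Feasibility.}
Identify each root with its market, and consider a component of the union of
the chosen edge sets. Add the export inequalities of the components of the
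individual solutions that form it. Each market export cancels against the
target of its root, up to less than $1/n$. So the original nodes in the
component have total charge greater than $-1$. This charge is an integer.

\smallskip\noindent{\bf Cost.}
Follow an optimum through the levels, and let $F^*_M$ be its edges in the local
instance of $M$. Give the market the export $x^*_M$ of the root component of
$F^*_M$. This is the charge of a set of original nodes, and is at most $b(M)$
because the other components are feasible. With this export the current
instance remains feasibly solved. Adding the zero-cost edges at the root makes
$F^*_M$ an $x^*_M$-solution. By \eqref{eq:dual},
\[
h_M(x^*_M)\le\sum_{\text{markets }M'\text{ in }M}h_{M'}(x^*_{M'})
+(2+14\ga)c(F^*_M)+3\ga w_M.
\]
The export costs telescope both here and in the expansion. Let $c^*$ be the
total cost of the edges derived from the optimum. Our solution costs at most
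\[
(2+14\ga)c^*+\sum_M\bigl((4\ga+96R/K)w_M+O(\rho_M)\bigr).
\]
Lemma~\ref{l:centers} gives $\rho_M\le8kRw_M/K$, and the constant in $O(\rho_M)$
depends only on $\ga$. For large $K$ the sum is thus at most $5\ga\sum_Mw_M$.

Now follow a minimum spanning tree on the negative nodes through the levels.
It keeps the current terminals connected. Its edges in the local instance of
$M$, with at most one more root edge, connect the terminals and the root. That
edge costs $4t\le16Rw_M/K\le w_M/2$. So by Lemma~\ref{l:cut}, the expectation of
$\sum_Mw_M$ is at most $2(1+\ga)\mst(T)$. The expectation of $c^*$ is at most
$(1+\ga)\opt$. Take $\ga$ small in terms of $\ep$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}} \label{s:main}

It suffices to obtain ratio $2+O(\ep)$ for $\ep\le1$. The algorithm of Zhao and
Xiao \cite[Theorem~2]{ZX} finds in polynomial time a feasible forest $F_0$ with
$c(F_0)\le9\opt$. Assume that its cost is positive. Delete the edges that cost
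more than $c(F_0)$, and round the others up to positive multiples of
$\ep c(F_0)/n$. This raises the cost of any forest by $O(\ep)\opt$. After
scaling, the costs are polynomially bounded positive integers. We will obtain
expected cost $(2+O(\ep))\opt+O(\ep)c(F_0)$. This bound adds over the components
of $G$, so assume that $G$ is connected.

\smallskip\noindent{\bf Clustering.}
Contract each component of $F_0$ into an {\bf atom}, whose {\bf mass} is its
edge cost. Give it a budget of $\ep^{-2}$ times its mass, and run the clustering
of \cite{BHM}. Clusters start as atoms. A cluster $S$ is active while it has an
atom with budget left. It then raises $y_S$ at unit rate and charges the growth
to such atoms. An edge between two clusters whose load reaches its cost is added,
and the clusters merge. When no active cluster remains, repeatedly delete an
edge that is the only remaining one crossing some cluster that became inactive.
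Let $F_1$ be the resulting forest. At no time is an inactive cluster a leaf of
$F_1$, so the degree argument of \cite{GW} gives
\[
c(F_1)\le2\sum_Sy_S=2\ep^{-2}c(F_0).
\]

Consider clusters $S\subs S'$ with positive growth, and atoms $A,A'$ charged by
them. Suppose that the path between $A$ and $A'$ loses an edge. Its first deleted
edge was the only one crossing some inactive cluster $C$, and $C$ contains
exactly one of $A,A'$. An inactive cluster that contains a charged atom contains
the cluster that charged it. So $S\subs C$ and $A'\notin C$, and no edge of $F_1$
crosses $C$. Taking $S=S'$ shows that all atoms charged by $S$ lie in one tree
$H_S$ of $F_1$. In general,
\begin{equation} \label{eq:trees}
S\subs S'\quad\Longrightarrow\quad
H_{S'}=H_S\ \text{ or }\ H_{S'}\text{ avoids }S.
\end{equation}

\smallskip\noindent{\bf Selecting clusters.}
Process the clusters with $y_S>0$ in order of formation. Let $w_S$ be the cost
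of the subtree $H_S[S]$ plus the masses of its atoms. Let $p_S$ be the mass of
those of its atoms that are not yet assigned. Call $S$ {\bf light} if
$w_S\le\ep^{-3}p_S$, and {\bf heavy} otherwise. Select a light $S$ with
probability $\min\{1,\ep y_S/p_S\}$, and in that case assign these atoms to $S$.

\begin{lemma} \label{l:select}
Fix an optimum $F^*$. The expected mass assigned to clusters crossed by $F^*$
is at most $\ep\,\opt$. The expected mass left unassigned is at most $4\ep c(F_0)$.
\end{lemma}
\begin{proof}
The expected mass assigned to $S$ is at most $\ep y_S$. So the first claim
follows from \eqref{eq:pack}.

For each tree $H$ of $F_1$, the maximal heavy clusters with $H_S=H$ are disjoint.
An unassigned atom charged by a heavy cluster is counted in $p_S$ for one of
these. Such atoms have total mass at most $\ep^3(c(F_1)+c(F_0))\le3\ep c(F_0)$.
The other unassigned atoms spent their whole budgets on light clusters with
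$\ep y_S<p_S$. The expected sum of $\ep y_S$ over all such clusters equals the
expected mass assigned to them, which is at most $c(F_0)$. Hence these atoms
have expected budget at most $c(F_0)/\ep$, and expected mass at most $\ep c(F_0)$.
\end{proof}

\smallskip\noindent{\bf Solving the selected clusters.}
We keep a partition of $V$ into classes, each connected by bought edges. Initially
we buy $F_0$ on the unassigned atoms, which become classes, and all other nodes
are singleton classes. Take the selected clusters $S$ in order of formation.
Contract the classes in $S$ and sum their charges. Apply Theorem~\ref{t:light},
with accuracy $\ep^4$, to the shortest-path metric on these classes. Buy its
solution and merge the classes in each of its components. Afterwards every class
in $S$ has non-negative charge. So the final edge set is feasible.

Let $\opt_S$ be the optimum of the instance solved at $S$. By \eqref{eq:trees},
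an assigned atom is assigned to the smallest selected cluster containing it.
Hence, when $S$ is reached, the nodes of its assigned atoms are still singleton
classes, and all other classes in $S$ are non-negative. The edges of $F_0$ in
these atoms show that the instance is feasible and $\opt_S\le p_S$. Its terminals
have a spanning tree of cost at most $2w_S\le2\ep^{-3}p_S$.

Suppose that $F^*$ does not cross $S$. Remove from $F^*[S]$ the edges inside the
smaller selected clusters that $F^*$ does not cross. The maximal ones among these
were already partitioned into non-negative classes, and the rest of $S$ is
partitioned into components of $F^*$. So the remaining edges solve the instance
at $S$. These edge sets are disjoint for different $S$. Using $\opt_S\le p_S$ for
the crossed clusters, Lemma~\ref{l:select} bounds the expectation of
$\sum_S\opt_S$ by $(1+\ep)\opt$. Since the selected clusters have
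$\sum_Sp_S\le c(F_0)$, the expected total cost is at most
\[
(2+\ep^4)(1+\ep)\opt+2\ep c(F_0)+4\ep c(F_0).
\]
This proves Theorem~\ref{t:main}. \qed

\section{Concluding remarks} \label{s:cr}

The exponent of the running time grows very fast with $1/\ep$, and we have made
no attempt to reduce it. Randomness enters only through the radii in
Section~\ref{s:dense} and the selection in Section~\ref{s:main}. We have not
removed it.

The factor $2$ comes from the degree count in Lemma~\ref{l:prune}. All other
steps lose an arbitrarily small amount. We do not obtain a ratio below $2$, which
is now known for Steiner Forest and for $k$-MST \cite{AGHJM,GT,GHJMY}. Can the
savings behind those results be combined within Theorem~\ref{t:lagrange}?

\end{document}
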